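# Cowsik's question and Hilbert's fourteenth problem in dimension three, in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every regular local ring of dimension at least three has a prime ideal whose symbolic Rees algebra is not Noetherian. Over every field, the monomial curve $(t^{73},t^{99},t^{440},t^{720})$ has a non-Noetherian symbolic Rees algebra, so the blow-up of $\mathbb P(73,99,440,720)$ at a general point is never a Mori dream space. Over every field, Hilbert's fourteenth problem has a negative answer in three variables.

## 1. Introduction

Hashimoto and Kurano [HK] computed the canonical module of a Cox ring under the hypothesis that the ring is Noetherian. Their first example is the extended symbolic Rees algebra of a monomial curve. For such rings the hypothesis is itself the main problem. Cowsik [Co] asked whether the symbolic Rees algebra
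$$R_s(P)=\bigoplus_{m\ge0}P^{(m)}T^m$$
is Noetherian for every prime $P$ of a regular local ring or of a polynomial ring.

**Previous results.** In characteristic zero, Roberts [R1, R2] gave counterexamples. Goto, Nishida and Watanabe [GNW] found counterexamples among monomial curves in $\mathbb A^3$, and many more are now known [GK, He, K3]. The examples of [R2] and [GNW] become Noetherian in positive characteristic [K1, Cu, GNW].

Over an arbitrary field, Sannai and Tanaka [ST] constructed a prime counterexample in twelve variables. In three variables and characteristic $p\ge5$, Kurano [K2] found an ideal with non-Noetherian symbolic Rees algebra, but it is not prime. Toric surfaces of larger Picard number whose blow-ups are not Mori dream spaces in characteristic $p$ appear in [CLTU].

Hilbert's fourteenth problem asks whether $L\cap K[x_1,\dots,x_n]$ is finitely generated for every field $K\subset L\subset K(x_1,\dots,x_n)$. Zariski [Za] proved this when $\operatorname{trdeg}_KL\le2$. Kuroda [Ku] gave a counterexample with $n=3$ in characteristic zero. Totaro [T1] gave counterexamples over every field with $n=16$, which are rings of linear invariants.

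**New results.**

**Theorem A.** *Let $R$ be any regular local ring of dimension $n\ge3$, with regular parameters $x,y,z,u_1,\dots,u_{n-3}$. Let $P$ be the kernel of*
$$R\longrightarrow R[t]/(x-t^{333},\ y-t^{1926}-t^{1961},\ z-t^{218},\ u_1,\dots,u_{n-3}).$$
*Then $P$ and $P\widehat R$ are prime, $\dim R/P=1$, and $R_s(P)$ is not Noetherian.*

In dimension at most two, every prime of a regular local ring is a complete intersection. So Cowsik's question has a positive answer for a regular local ring **if and only if** its dimension is at most two. Theorem A applies to $\mathbb F_p[[x,y,z]]$ and $\mathbb Z_p[[x,y]]$. By localization, it also gives a prime counterexample in $K[x,y,z]$ for every field $K$.

**Theorem B.** *Over every field, the ideal $\mathfrak p$ of the monomial curve $(t^{73},t^{99},t^{440},t^{720})$ has a non-Noetherian symbolic Rees algebra. The blow-up of $\mathbb P(73,99,440,720)$ at $[1:1:1:1]$ has a nef and big divisor that is not semiample. In particular, it is not a Mori dream space.*

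**Theorem C.** *For every field $K$ there is a field $K\subset L\subset K(s,u,v)$ such that $L\cap K[s,u,v]$ is not finitely generated.*

Thus Zariski's bound is sharp over every field.

To my knowledge, Theorem A is new for finite residue fields and in mixed characteristic, and Theorem C is new in positive characteristic. Theorem B gives the first monomial curve, in any embedding dimension, with non-Noetherian symbolic Rees algebra in positive characteristic. I do not settle the case of *monomial* curves in $\mathbb A^3$ in positive characteristic, which remains open (see [K2]).

**Method.** The characteristic zero examples rest on line bundles of infinite order on curves, and these have finite order over $\overline{\mathbb F}_p$. For Theorems A and B we use a non-normal toric surface instead. Its normalization carries a pencil that is incompatible with the gluing. This type of obstruction to semiampleness is familiar from Keel [Ke] and Kollár [Ko]. The row counting in §3 follows González and Karu [GK]. Section 5 combines an overweight deformation in the sense of Teissier [Te] with the argument behind Huneke's criterion [Hu].

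Theorem C is proved independently. It uses rings of polynomials of bounded growth, as in [MN, Mo], and a Frobenius obstruction inspired by Totaro [T2].

## 2. Two subfields of $K(X)$

**Lemma 1.** *Let $K$ be any field and $F=(1-X)^3/X$. Then $K(F)\cap K(X^6)=K$.*

*Proof.* We may assume that $K$ is algebraically closed, of characteristic $p\ge0$. Let $\kappa$ be the number of sixth roots of unity in $K$. Thus $\kappa=3$ if $p=2$, $\kappa=2$ if $p=3$, and $\kappa=6$ otherwise.

Suppose that $\psi\in K(T)$ is nonconstant and that $\psi(F)$ is invariant under $X\mapsto\zeta X$ whenever $\zeta^6=1$. Extracting $p$-th roots preserves this property, so we may assume $\psi'\ne0$. Expand at $T=\infty$:
$$T\psi'(T)=c_0T^N\bigl(1+cT^{-1}+O(T^{-2})\bigr),\qquad c_0\ne0.$$
Here $N\neq0$ in $K$, because $c_0$ is $N$ times a coefficient of $\psi$.

The function
$$\Theta=X\frac{d}{dX}\psi(F)=-F\psi'(F)\,\frac{1+2X}{1-X}$$
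is also invariant. So only exponents divisible by $\kappa$ occur in its expansions in $X$ and in $Z=1/X$. Put $M=3N-1$. Since $F=-Z^{-2}(1-Z)^3$, these expansions are nonzero constant multiples of
$$X^{-N}(1-X)^{M}(1+2X)\bigl(1+cX+O(X^2)\bigr),\tag{1}$$
$$Z^{-2N}(1-Z)^{M}(2+Z)\bigl(1-cZ^2(1-Z)^{-3}+O(Z^4)\bigr).\tag{2}$$

If $p=2$, the leading exponents are $-N$ and $1-2N$. They cannot both be divisible by $3$.

If $p=3$, then (2) equals $-Z^{-2N}(1-Z^3)^N(1-cZ^2+O(Z^4))$. The odd exponent $3-2N$ occurs with coefficient $N\ne0$, a contradiction.

In all other characteristics, the coefficient of $X^{1-N}$ in (1) and the coefficients of $Z^{1-2N}$ and $Z^{2-2N}$ in (2) must vanish:
$$c+2-M=0,\qquad 1-2M=0,\qquad M^2-2M-2c=0.$$
The first two equations give $M=1/2$ and $c=-3/2$. The third then reads $9/4=0$, a contradiction. ∎

## 3. A binomial hypersurface

Fix positive integers $k,l$ with
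$$\gcd(k,l)=\gcd(l,6)=1,\qquad 3\mid k+l.$$
Give $x,y,z,w$ the degrees
$$\deg x=9l,\qquad \deg y=18k,\qquad \deg z=k+3l,\qquad \deg w=kl.$$
Note that $\gcd(9l,k+3l)=1$. Put
$$G=K[x,y,z,w]/(x^6y-z^{18}),\qquad \delta=18(k+3l),\qquad d=3kl.$$
The relation has degree $\delta$, and
$$\deg x\cdot\deg y\cdot\deg z\cdot\deg w=\delta d^2.\tag{3}$$

The ring $G$ is a three-dimensional graded domain. It embeds in $K[x^{\pm1},z^{\pm1},w^{\pm1}]$ by $y=z^{18}/x^6$. Write $\operatorname{ord}f$ for the order of vanishing of $f\in G$ at $(x,z,w)=(1,1,1)$.

**Proposition 2.** *For $m\geq 0$, the space $\{f\in G_D:\operatorname{ord}f\ge m\}$ is zero if $D<dm$. It has dimension at most one if $D=dm$.*

*Proof.* **Coordinates.** Set
$$X=x^{-l}z^{3l}w^{-3},\qquad Y=x^{(k+l)/3}z^{-l}w^{-2}.$$
The cross product of their exponent vectors is the primitive vector $-(9l,k+3l,kl)$. Hence $X,Y$ form a basis of the group of Laurent monomials of degree zero, and extend to a basis of the group of all Laurent monomials. Therefore, for a monomial $M$, the order of $M\cdot g(X,Y)$ is the order of $g$ at $(1,1)$.

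Define
$$\lambda(x^\alpha z^\beta w^\gamma)=\Bigl(\frac{3\alpha+\beta}{k},\ \frac\beta l,\ \gamma\Bigr).$$
Its values are as follows.

| $x$ | $y$ | $z$ | $w$ | $X$ | $Y$ |
|---|---|---|---|---|---|
| $(3/k,0,0)$ | $(0,18/l,0)$ | $(1/k,1/l,0)$ | $(0,0,1)$ | $(0,3,-3)$ | $(1,-1,-2)$ |

A monomial with value $(\lambda_1,\lambda_2,\lambda_3)$ has degree $kl(3\lambda_1+\lambda_2+\lambda_3)$. All three coordinates are nonnegative on monomials of $G$.

Choose a Laurent monomial $M$ of degree $D$ with $\lambda(M)=(a_1,a_2,a_3)$ and $0\le a_1<1$. Every monomial of $G_D$ is then $MX^iY^j$ with
$$j\ge0,\qquad i\in I_j=\Bigl[\frac{j-a_2}3,\ \frac{a_3-2j}3\Bigr].$$
These intervals are nested: $I_{j+1}\subset I_j$. A nonempty $I_j$ has length $D/d-a_1-j$. Let $V$ be the span of all $X^iY^j$ with $j\ge0$ and $i\in I_j$. Then $G_D\subset MV$.

**The inequality.** Let $g=\sum_{j=0}^Jg_j(X)Y^j\in V$ have order at least $m$, with $g_J\ne0$. When $g$ is expanded in powers of $Y-1$, the coefficient of $(Y-1)^J$ is $g_J$. So $g_J$ has order at least $m-J$ at $X=1$. This order is at most the difference between the largest and smallest exponents of $g_J$. Therefore
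$$m-J\le D/d-a_1-J,$$
and $D\ge dm$.

**The case of equality.** Suppose $D=dm$. Then $a_1=0$, both endpoints of $I_J$ are integers, and $g_J$ is a constant multiple of $X^{(J-a_2)/3}(1-X)^{m-J}$. The Laurent polynomial
$$h_J=X^{(J-a_2)/3}(1-X)^{m-J}(1-Y)^J$$
has order $m$, and it lies in $V$ because the intervals are nested. Subtract a multiple of $h_J$ from $g$ and repeat. This shows that $g$ is a linear combination of the $h_j$ with $j\equiv a_2\pmod 3$.

Let $j_0\in\{0,1,2\}$ be congruent to $a_2$. We obtain
$$g=h_{j_0}\cdot A\!\left(\frac{X(1-Y)^3}{(1-X)^3}\right)$$
for a nonzero polynomial $A$. In particular,
$$g(X,0)=h_{j_0}(X,0)\,A(1/F)\ne0.$$

**The gluing.** Now let $Mg$ and $M\tilde g$ be nonzero elements of $G_{dm}$ of order at least $m$, with polynomials $A$ and $\tilde A$. The terms of $Mg(X,0)$ and $M\tilde g(X,0)$ are monomials of $G$ with $\lambda_1=0$. By the table, they are monomials in $y$ and $w$.

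The quotient of two such terms has the form $X^i=y^\alpha w^\gamma$ with $\alpha,\gamma\in\mathbb Z$. Comparing $\lambda_2$ gives $il=6\alpha$, so $6\mid i$. Hence
$$\frac{A(1/F)}{\tilde A(1/F)}=\frac{g(X,0)}{\tilde g(X,0)}\in K(X^6).$$
By Lemma 1, $A$ and $\tilde A$ are proportional. So are $g$ and $\tilde g$. ∎

## 4. Monomial curves: proof of Theorem B

We prove the theorem for the curve $(t^{9l},t^{18k},t^{k+3l},t^{kl})$ whenever $k,l$ are as in §3 and $\delta<d$. This is an infinite family. The choice $(k,l)=(40,11)$ gives the degrees $99,720,73,440$, with $\delta=1314$ and $d=1320$.

The curve is smooth inside the torus. So a homogeneous polynomial lies in $\mathfrak p^{(m)}$ exactly when it vanishes to order at least $m$ at $(1,1,1,1)$. In particular, symbolic powers commute with field extension, and we may assume that $K$ is algebraically closed.

Let $W$ be the blow-up of $\operatorname{Proj}K[x,y,z,w]$ at the smooth point $e=[1:1:1:1]$. Let $E$ be the exceptional divisor and $H$ the pullback of the $\mathbb Q$-Cartier class $\mathcal O(1)$. Let $S=\operatorname{Proj}G$. Its open torus $S^\circ=\operatorname{Spec}K[X^{\pm1},Y^{\pm1}]$ contains $e$, so its strict transform $\tilde S$ has class $\delta H-E$. Put
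$$\mathcal D=dH-E\sim_{\mathbb Q}\tilde S+(d-\delta)H.$$

**Step 1: $\mathcal D$ is nef and big.** The displayed decomposition shows that $\mathcal D$ is big, and nonnegative on curves not contained in $\tilde S$.

By the table in §3, the normalization $S^\nu$ is the toric surface of the triangle with vertices $(0,0),(3,0),(1,3)$. This triangle corresponds to $3dH$, as one sees by taking $M=w^9$. Consider its two sections
$$(1-X)^3,\qquad X(1-Y)^3.$$
On each edge and each vertex of the triangle, one of them restricts to a nonzero monomial. So they have no common zero on the toric boundary. In the torus their only common zero is $e$, where their leading forms are coprime cubics.

These two sections therefore generate the pullback of $3\mathcal D$ to $\operatorname{Bl}_eS^\nu$. That surface maps onto $\tilde S$, so $\mathcal D$ is nef.

**Step 2: a common zero.** We claim that there is a point $q\in S^\circ\setminus\{e\}$ at which every homogeneous $f\in\mathfrak p^{(m)}$ with $m>0$ and $\deg f\le dm$ vanishes.

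If all such $f$ vanish on $S$, any $q$ will do. Otherwise choose one, $f_0\in\mathfrak p^{(m_0)}$, whose image $\bar f_0\in G$ is nonzero. It vanishes at $e$, hence along a curve in $S^\circ$. Choose $q\neq e$ on that curve.

Let $f\in\mathfrak p^{(m)}$ be another such element with $\bar f\ne0$. By Proposition 2, $\deg f_0=dm_0$ and $\deg f=dm$, and the elements $\bar f^{\,m_0}$ and $\bar f_0^{\,m}$ are proportional. So $f(q)=0$, which proves the claim. In particular, $\mathcal D$ is not semiample.

**Step 3: conclusion.** Suppose that $R_s(\mathfrak p)$ is generated over $K[x,y,z,w]$ by finitely many homogeneous elements $f_iT^{m_i}$ with $m_i>0$. By Step 2 there is a rational $\eta>0$ such that
$$\deg f_i>(d+\eta)m_i\quad\text{whenever }f_i(q)\ne0.$$
Then for every $m>0$, all elements of $\mathfrak p^{(m)}$ of degree $(d+\eta)m$ vanish at $q$.

But $(d+\eta)H-E$ is ample, because $\mathcal D$ is nef and $cH-E$ is ample for $c\gg0$. So some multiple of it has a section that does not vanish at $q$. This is a contradiction. ∎

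## 5. Regular local rings: proof of Theorem A

Let $\mathfrak m$ be the maximal ideal of $R$ and $K=R/\mathfrak m$. We use §3 with $(k,l)=(107,37)$. The degrees of $x,y,z,w$ are $333,1926,218,3959$. Also $\delta=3924$ and $d=11877$. The point of this choice is that $\deg w=\delta+35>\delta$.

Let $\mathcal V$ be the quotient of $R[t]$ in the statement. It is finite over $R$, and local with maximal ideal $(t)$ and residue field $K$. It has dimension at least one, since it is cut out by $n$ equations in dimension $n+1$. So $\mathcal V$ is a discrete valuation ring.

It follows that $P$ is prime and $\dim R/P=1$. The ring $\widehat R/P\widehat R$ embeds in $\widehat{\mathcal V}$, so it is a domain. Writing $e$ for multiplicity and $\ell$ for length, we also have
$$e(x;R/P)\le\ell(\mathcal V/x\mathcal V)=333.\tag{4}$$

Put $w=x^6y-z^{18}\in R$. Give $x,y,z,w$ the weights above, and give each $u_i$ weight $d$. Let $\mathcal F_j\subset R$ be the ideal generated by the monomials in $x,y,z,w,u_i$ of weight at least $j$. For $0\ne f\in R$, let $\nu(f)$ be the largest $j$ with $f\in\mathcal F_j$, and let $\operatorname{in}f$ be its class in $\mathcal F_j/\mathcal F_{j+1}$.

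**Lemma 3.**

1. *There is an isomorphism $\operatorname{gr}_{\mathcal F}R\cong G':=G[u_1,\dots,u_{n-3}]$.*
2. *If $0\ne f\in P^{(m)}$, then $\nu(f)\ge dm$, and the image of $\operatorname{in}f$ in $G=G'/(u_1,\dots,u_{n-3})$ has order at least $m$.*

*Proof.* Since $\deg w>\delta$, there is a natural surjection $G'\to\operatorname{gr}_{\mathcal F}R$.

Adjoin variables $t,\xi,\zeta,\omega,\upsilon_i$ to $R$, and localize at $(\mathfrak m,t,\xi-1,\zeta-1,\omega-1,\upsilon_i)$. Let $A$ be the quotient by the $n$ relations
$$x=t^{333}\xi,\qquad z=t^{218}\zeta,\qquad y=t^{1926}\xi^{-6}(\zeta^{18}+t^{35}\omega),\qquad u_i=t^d\upsilon_i.$$
Then $w=t^{3959}\omega$ in $A$. We have $\dim A\ge n+1$, and the maximal ideal of $A$ is generated by the $n+1$ elements $t,\xi-1,\zeta-1,\omega-1,\upsilon_i$. So $A$ is regular, with these parameters. Moreover, $A/tA$ is the local ring of $K[\xi,\zeta,\omega,\upsilon_i]$ at $(1,1,1,0)$.

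An element $f\in\mathcal F_j$ can be written uniquely as $t^jf^*$ with $f^*\in A$. The rule $f\mapsto f^*\bmod t$ defines a map $\mathcal F_j/\mathcal F_{j+1}\to A/tA$. Its composite with $G'_j\to\mathcal F_j/\mathcal F_{j+1}$ is the substitution
$$(x,y,z,w,u_i)\mapsto(\xi,\ \zeta^{18}/\xi^6,\ \zeta,\ \omega,\ \upsilon_i),$$
which is injective. This proves (1).

Let $Q=(\xi-1,\zeta-1,\omega-1,\upsilon_i)A$. Then $A/Q=\mathcal V$, so $Q$ contracts to $P$. The ideal $Q^m$ is $Q$-primary, and $t\notin Q$. Hence $f\in P^{(m)}$ implies $f^*\in Q^m$. So $\operatorname{in}f$ vanishes to order at least $m$ at $(1,1,1,0)$.

Write $\operatorname{in}f=\sum_\alpha g_\alpha u^\alpha$ with $g_\alpha\in G$. Then
$$\operatorname{ord}g_\alpha\ge m-|\alpha|,\qquad \deg g_\alpha=\nu(f)-d|\alpha|.$$
By Proposition 2, a nonzero $g_\alpha$ satisfies $\deg g_\alpha\ge d\operatorname{ord}g_\alpha$. This gives $\nu(f)\ge dm$. The statement about the image in $G$ is the case $\alpha=0$. ∎

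Now suppose that $R_s(P)$ is Noetherian.

**Step 1: a reduction with $n-1$ generators.** For some $m>0$, the ideal $I=P^{(m)}$ satisfies $I^i=P^{(mi)}$ for all $i$. As $x\notin P$, the element $x$ is a nonzerodivisor on every $R/I^i$, and hence on $\operatorname{gr}_IR$. So $\operatorname{gr}_IR\otimes_RK$ has dimension at most $n-1$.

Apply graded Noether normalization, and replace $m$ by a multiple. We obtain a reduction $J=(f_1,\dots,f_{n-1})$ of $P^{(m)}$.

Since $\sqrt J=P$, the sequence $f_1,\dots,f_{n-1},x$ is regular. Also
$$\ell(R_P/JR_P)=e(P^mR_P)=m^{n-1}.$$
The associativity formula and (4) give
$$\ell\bigl(R/(J,x)\bigr)=m^{n-1}e(x;R/P)\le333\,m^{n-1}.\tag{5}$$

**Step 2: comparing multiplicities.** Put $\nu_i=\nu(f_i)$, so that $\nu_i\ge dm$. Let $N$ be a common multiple of the $\nu_i$ and of all the weights.

A monomial of weight at least $Ni$ in our $n+1$ elements is divisible by a product of $i-n-1$ pure powers, each of weight $N$. Hence, for large $i$,
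$$\mathcal F_N^{\,i}\subset\mathcal F_{Ni}\subset\mathcal F_N^{\,i-n-1}.$$
By Lemma 3(1) and (3), $\ell(R/\mathcal F_j)\sim j^n/(n!\,d^{n-1})$. Therefore $e(\mathcal F_N)=N^n/d^{n-1}$.

The parameter ideal
$$\mathfrak a=(f_1^{N/\nu_1},\dots,f_{n-1}^{N/\nu_{n-1}},x^{N/333})$$
is contained in $\mathcal F_N$. By (5),
$$\frac{N^n}{d^{n-1}}=e(\mathcal F_N)\le e(\mathfrak a)\le\frac{N^nm^{n-1}}{\nu_1\cdots\nu_{n-1}}\le\frac{N^n}{d^{n-1}}.$$
So equality holds throughout, and $\nu_i=dm$ for all $i$.

**Step 3: the contradiction.** Rees's theorem [Re] states that if two nested $\mathfrak m$-primary ideals in a formally equidimensional local ring have the same multiplicity, then the smaller is a reduction of the larger. So $\mathcal F_N^{\,r}=\mathfrak a\mathcal F_N^{\,r-1}$ for some $r$.

Taking classes in $G'_{Nr}$, we find that a power of each variable lies in the ideal $(\operatorname{in}f_1,\dots,\operatorname{in}f_{n-1},x)$. Let $g_i\in G_{dm}$ be the image of $\operatorname{in}f_i$. Then $G/(g_1,\dots,g_{n-1},x)$ is Artinian.

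By Lemma 3(2) and Proposition 2, the $g_i$ span a space of dimension at most one. So the ideal $(g_1,\dots,g_{n-1},x)$ is generated by two elements. This contradicts $\dim G=3$. ∎

## 6. Hilbert's fourteenth problem: proof of Theorem C

The notation in this section is independent of the earlier sections.

### 6.1. The exponents

Let $p=\operatorname{char}K$. Choose $m,n,a,b$ as follows.

| | $m$ | $a$ | $n$ | $b$ |
|---|---|---|---|---|
| $p=0$ | $2$ | $1$ | $3$ | $1$ |
| $p=2$ | $3$ | $1$ | $170$ | $7$ |
| $p$ odd | $2$ | $1$ | $p(p^2+p+1)$ | $(p+1)/2$ |

Put $N=mn$, $r=an+bm$ and $h=x^m-y^n$. In all cases $\gcd(m,n)=1$, $m\ne0$ in $K$, and $r<N$. If $p>0$, then $p\mid N$ and $p\nmid r$.

Below, $q$ denotes a power of $p$, possibly $1$. If $p=0$, we only allow $q=1$.

**Lemma 4.** *If $e=\lceil qr/N\rceil-1$, then $h^e\notin(x^{aq},y^{bq})$.*

*Proof.* For $q=1$ we have $e=0$, so assume $p>0$. We have $r/N=a/m+b/n$. In base $p$,
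$$\tfrac am=0.\overline{01},\quad \tfrac bn=0.0\,\overline{00010101}\qquad(p=2),$$
$$\tfrac am=0.\overline{c},\quad \tfrac bn=0.0\,\overline{0\,c\,c}\qquad\bigl(p\text{ odd},\ c=\tfrac{p-1}2\bigr).$$
In both cases the expansions do not terminate, and they add without carries.

Let $i$ and $j$ be the integers formed by their first $\log_pq$ digits. Then $mi<aq$, $nj<bq$ and $i+j=e$. By Lucas's theorem, $\binom ei\ne0$ in $K$. So the monomial $x^{mi}y^{nj}$ occurs in $h^e$, and it lies outside $(x^{aq},y^{bq})$. ∎

### 6.2. A valuation at infinity

Set $\deg x=n$ and $\deg y=m$. Let $X=x^m/y^n$, and let $t$ be a Laurent monomial of degree $-1$. Then
$$K[x^{\pm1},y^{\pm1}]=K[t^{\pm1},X^{\pm1}].$$
The element $\sigma=t^Nh$ is $X-1$ times a power of $X$. So this ring embeds in
$$\Omega=K[[t,\sigma]][t^{-1}].$$

A nonzero $f\in\Omega$ can be written as $t^{-D}f_0(\sigma)$ plus terms with higher powers of $t$, where $f_0\ne0$. We call $D$ its *degree* and $t^{-D}f_0(\sigma)$ its *leading form*. For polynomials these are the usual weighted notions.

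The $\sigma$-order of a homogeneous polynomial is the exponent of the largest power of $h$ dividing it. Hence:

$(*)$ A nonzero homogeneous polynomial of degree $D$ has $\sigma$-order at most $D/N$.

Put
$$\gamma=x^{m-a}y^{-b},\qquad H=h+\gamma.$$
Since $\deg\gamma=N-r$, we have $t^NH\equiv\sigma\pmod{t^r}$. So $t$ and $t^NH$ are coordinates of $K[[t,\sigma]]$. Each $f\in\Omega$ therefore has a unique expansion
$$f=\sum_{i\in\mathbb Z,\ j\ge0}c_{ij}t^iH^j,\qquad c_{ij}=0\text{ unless }Nj-i\le\deg f.\tag{6}$$
Define
$$\nu(f)=\min\{i:c_{ij}\ne0\text{ for some }j\},\qquad B_c=\{f\in K[x,y]:\nu(f)\ge-c\}.$$

**Lemma 5.** *The space $B_N$ is infinite-dimensional.*

*Proof.* The polynomials of degree at most $kN$ form a space of dimension at least $Nk^2/2$, which is the area of their triangle of exponents. By (6), the condition $\nu(f)\ge-N$ imposes at most
$$\sum_{j=0}^{k-1}N(k-j-1)=Nk(k-1)/2$$
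linear equations on this space. Thus $\dim B_N\ge Nk/2$ for every $k$. ∎

**Lemma 6.** *$B_0=K$.*

*Proof.* Let $f\in B_0$. Write $f=\Psi(H)+\rho$, where $\Psi$ is a polynomial and $\rho$ collects the terms of (6) with $i\ge1$. If $\rho\neq 0$ has degree $D'$, then its leading form has $\sigma$-order greater than $D'/N$. By $(*)$, it is not the leading form of a polynomial.

Consider the polynomial
$$g=f-\Psi(h)=\Delta+\rho,\qquad\text{where }\Delta=\Psi(H)-\Psi(h).$$
If $\Psi$ is constant, then $g=\rho$. So $\rho=0$ and $f$ is constant. Assume from now on that $\Psi$ is nonconstant.

For $j\ge1$, let $q_j$ be the largest power of $p$ dividing $j$, with $q_j=1$ if $p=0$. Then $H^j-h^j$ has leading form
$$(j/q_j)\,\gamma^{q_j}h^{j-q_j},$$
of degree $Nj-rq_j$.

These degrees are pairwise distinct. This is clear for indices with the same $q_j$. If $q_j<q_{j'}$, equality of the degrees would give
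$$N\,\frac{j-j'}{q_j}=r\Bigl(1-\frac{q_{j'}}{q_j}\Bigr).$$
The left side is divisible by $p$ and the right side is not.

It follows that $\Delta$ has leading form $c\gamma^qh^{j-q}$ and degree $D=Nj-rq$, for some $j\geq 1$, with $q=q_j$ and $c\neq0$. We have $\deg\rho\le D$, since otherwise $g$ and $\rho$ would have the same leading form.

The degree $D$ part of $\rho$ has $\sigma$-order greater than $D/N=j-qr/N$. That order is therefore at least $j-e$, where $e=\lceil qr/N\rceil-1<q$. So the degree $D$ part of $g$ satisfies
$$g_D\equiv c\gamma^qh^{j-q}\pmod{h^{j-e}}\qquad\text{in }K[x^{\pm1},y^{\pm1}].$$

Since $h$ is coprime to $xy$, there are polynomials $g_1,g_2$ with $g_D=h^{j-q}g_1$ and
$$cx^{mq}-x^{aq}y^{bq}g_1=h^{q-e}g_2.$$
Multiply by $h^e$ and use $h^q=x^{mq}-y^{nq}$. This gives
$$x^{mq}(ch^e-g_2)+y^{nq}g_2\in(x^{aq}y^{bq}).$$
As $a<m$, reduction modulo $x^{aq}$ shows that $g_2\in(x^{aq})$. As $b<n$, reduction modulo $y^{bq}$ shows that $ch^e-g_2\in(y^{bq})$. Thus $h^e\in(x^{aq},y^{bq})$, contradicting Lemma 4. ∎

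A finitely generated nonnegatively graded algebra whose degree zero part is $K$ has finite-dimensional graded pieces. So by Lemmas 5 and 6, the algebra
$$B=\bigoplus_{c\ge0}B_cz^c\subset K[x,y,z]$$
is not finitely generated.

### 6.3. The subfield

Since $m\ne0$ in $K$, Hensel's lemma gives $\xi\in K[s]$ with $\xi(0)=1$ and
$$\xi^m-1+s^r\xi^{m-a}\equiv0\pmod{s^N}.$$
In $K[s^{\pm1},u,v]$ put
$$x=s^{-n}(\xi+s^Nu),\qquad y=s^{-m}(1+s^N),\qquad z=sv,$$
and let $L=K(x,y,z)$.

The equation $s^N-ys^m+1=0$ shows that $s$ and $s^{-1}$ are integral over $K[y]$. Hence $K[s^{\pm1},u,v]=K[s^{\pm1},x,z]$ is integral over $K[x,y,z]$. It follows that $x,y,z$ are algebraically independent. By normality of $K[x,y,z]$,
$$L\cap K[s^{\pm1},u,v]=K[x,y,z].$$

In $K[u]((s))$ we have
$$t=s(1+O(s)),\qquad X=1+O(s),\qquad H=mu+c_0+O(s)$$
for some $c_0\in K$. The last formula follows from the choice of $\xi$. The first two show that the substitution extends continuously to $\Omega$. The powers of $mu+c_0$ are linearly independent, so (6) gives
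$$\operatorname{ord}_sf=\nu(f)\qquad\text{for all }f\in K[x,y].$$

Thus $\sum_cf_c(x,y)z^c=\sum_cf_cs^cv^c$ lies in $K[s,u,v]$ exactly when $f_c\in B_c$ for all $c$. Therefore $L\cap K[s,u,v]=B$, which is not finitely generated. ∎
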